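# A HEREDITARY SHRINKING LEMMA FOR INDEXED LANGUAGES AND THE WORD PROBLEM OF $\mathbb Z^2$

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We strengthen Gilman's shrinking lemma and deduce that the word problem of $\mathbb Z^2$ is not an indexed language. More generally, a finitely generated amenable group has indexed word problem only if it is virtually cyclic.

## Section 1. Introduction.

Gilman's shrinking lemma [G, Theorem A] cuts every long word of an indexed language into boundedly many factors, any $m$ of which survive in a proper subproduct belonging to the language. Other necessary conditions for a language to be indexed are the pumping lemmas of Hayashi [H] and Smith [S]. Our Theorem A replaces Gilman's single factorization by a family of factorizations. The family does not depend on $m$, it reaches down to the individual letters, and its members are assembled from smaller members. The proof uses the subtrees of [H] and [G], Gilman's application of Higman's theorem, and the replacement of factors with a common nonterminal found in [R] and [S]. The extra strength comes from using all the factorizations together.

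Gilman's lemma was motivated by groups with indexed word problem. The groups with context-free word problem are the virtually free groups [MS], and it is an old question whether any other group has indexed word problem; see [GS] for a partial result. The standard test case is $\mathbb Z^2$. That its word problem is not indexed was conjectured by Elder [E] and, in an equivalent form, by Marsh in 1985 [M]. This word problem is known to be multiple context-free [Sa] and not tree-adjoining [KS]. Recently Yuyama [Y], using [BEEGL], showed that the word problem of $\mathbb Z^3$ is not a well-nested multiple context-free language. Those languages form a proper subclass of the indexed languages, and [Y] leaves the case of $\mathbb Z^2$ open even for that subclass.

We use Theorem A to prove Marsh's conjecture, and then to answer the question for all amenable groups. We do not answer it for arbitrary groups. For example, our results say nothing about hyperbolic surface groups.

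## Section 2. Results on Indexed Languages and Groups.

We write $|w|$ for the length of a word $w$. A *subproduct* of $u_1\cdots u_r$ is a product of some of the factors $u_i$ in their original order.

A *frame* of $w$ is a tuple $(x;u_1,\dots,u_r;y)$ with $w=xu_1\cdots u_ry$, $r\ge1$, and every $u_i$ nonempty. The $u_i$ are its *factors* and $r$ is its *size*. Suppose the factors are bracketed into $s$ nonempty groups of consecutive factors, with products $v_1,\dots,v_s$. The *outer frame* of this bracketing is $(x;v_1,\dots,v_s;y)$. The $j$th *inner frame* has as its factors the $u_i$ in the $j$th group; they are preceded by $xv_1\cdots v_{j-1}$ and followed by $v_{j+1}\cdots v_sy$.

**Theorem A.** *For every indexed language $L$ there are integers $c,k_1,k_2,\ldots\ge2$ such that each nonempty $w\in L$ has a family $\mathcal F$ of frames with the following properties.*

(1) *$\mathcal F$ contains the frame whose factors are all the letters of $w$.*

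(2) *If $(x;u_1,\dots,u_r;y)\in\mathcal F$ and $m\ge1$, then any $m$ or fewer of the $u_i$ occur in a subproduct $v$ of at most $k_m$ factors with $xvy\in L$.*

(3) *The factors of each frame in $\mathcal F$ can be colored with $c$ colors so that replacing any of them by factors of the same color turns $w$ into a word of $L$.*

(4) *Each frame in $\mathcal F$ of size $r\ge3$ has a bracketing into $s$ groups, $1<s<r$, whose outer frame and inner frames all belong to $\mathcal F$.*

All the frames supplied by (4) have size less than $r$. Theorem A is proved in Section 3. We first recover Gilman's lemma from it.

**Corollary 1.** [G, Theorem A] *Given an indexed language $L$ and $m\ge1$, there is a $k$ such that every $w\in L$ with $|w|\ge k$ is a product of more than $m$ and at most $k$ nonempty factors, any $m$ of which occur in a proper subproduct belonging to $L$.*

*Proof.* Put $h=\max(m,k_m)$ and $k=h^2+2$. By (1) some frame in $\mathcal F$ has size greater than $h$. Take one of least size $r$. By (4), $r\le h^2$. By (2) the factorization $xu_1\cdots u_ry$, with $x$ or $y$ dropped if empty, is as required. □

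In Corollary 1 the subproduct may be almost as long as $w$. Theorem A allows us to remove a fixed proportion of $w$, still with boundedly many cuts.

**Corollary 2.** *Given an indexed language $L$, there is an integer $k$ such that every $w\in L$ with $|w|\ge k$ is a product of at most $k$ factors having a subproduct $v\in L$ with $|w|/k\le|v|\le(1-1/k)|w|$.*

*Proof.* Put $h=k_1$, $k=8h^2$ and $n=|w|$. Call a frame in $\mathcal F$ *fine* if each of its factors has length at most $n/(4h)$ and their total length exceeds $n/2$. The frame in (1) is fine. Take a fine frame of least size; its size exceeds $2h$.

If one of its factors has length at least $n/k$, apply (2), keeping that factor. The resulting word has length between $n/k$ and $3n/4$.

Otherwise apply (4). The outer frame is not fine, so $|v_j|>n/(4h)$ for some $j$. The $j$th inner frame is not fine, so $|v_j|\le n/2$. Applying (2) to that inner frame replaces $v_j$ by a word of length at most $hn/k=n/(8h)$. The resulting word has length between $n/2$ and $n-n/(8h)$.

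In both cases it is enough to cut $w$ into $2h+3\le k$ pieces. □

Let $\Sigma$ be a finite alphabet and $\Sigma^*\to G$ a monoid homomorphism onto a group. The *word problem* of $G$ is the preimage of the identity. Indexed languages are closed under inverse homomorphism [A], [HU]. Hence having indexed word problem is independent of the generators and passes to finitely generated subgroups.

**Theorem B.** *The word problem of $\mathbb Z^2$ is not indexed.*

In Sections 4 and 5 we show that a word problem $L$ of $\mathbb Z^2$ violates the conclusion of Theorem A. This language does satisfy the conclusion of Corollary 1. Indeed, minimal nonempty zero-sum words have bounded length, so a long word of $L$ contains $m+1$ disjoint nonempty zero-sum subsequences of bounded length. Make their letters separate factors. Any $m$ factors miss one of these subsequences, which can then be deleted. Thus Theorem A is strictly stronger than Gilman's lemma. The lemma of [S] also holds for $L$, since $w$ may be pumped to its powers.

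**Corollary 3.** *The language MIX of all words over $\{a,b,c\}$ with equally many $a$'s, $b$'s and $c$'s is not indexed. In particular it is not a well-nested multiple context-free language.*

*Proof.* MIX is the word problem of $\mathbb Z^2$ for the generators $(1,0)$, $(0,1)$, $(-1,-1)$. □

The two assertions are Marsh's conjecture and the Kanazawa–Salvati conjecture; see [Y] for their history. In Section 6 we combine Theorem B with Corollary 2 to prove the following.

**Theorem C.** *If a finitely generated group has indexed word problem, then each of its finitely generated amenable subgroups is virtually cyclic.*

So for amenable groups, among them all solvable groups and all groups of intermediate growth, the word problem is indexed if and only if it is context-free.

## Section 3. Proof of Theorem A.

The first lemma is a form of [G, Lemma 1].

**Lemma 1.** *For each language $Y$ over a finite alphabet and each $m$ there is a $k$ such that any $m$ or fewer positions in a word of $Y$ are contained in a subsequence of length at most $k$ which belongs to $Y$.*

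*Proof.* For $m'\le m$ consider the words of $Y$ with exactly $m'$ letters underlined, as words over a doubled alphabet. By Higman's theorem [Hi] only finitely many of them are minimal in the subsequence order. Each of the words has a minimal one as a subsequence, and that subsequence must use all $m'$ underlined letters. □

We use indexed grammars as defined in [HU, Chapter 14]. Let $L\subseteq\Sigma^*$ have a grammar with nonterminals $N$ and start symbol $S$. By [A, Theorem 4.5] we may suppose that nonempty words are derived using only productions of the forms
$$A\to BC,\qquad A\to Bf,\qquad Af\to B,\qquad A\to a.$$
We start derivations from $S\#$, where $\#$ is a new index occurring in no production. This leaves $L$ unchanged and makes every index string in such a derivation nonempty.

For a nonterminal $A$ and an index $f$, let $Y(A,f)$ be the set of words in $(N\cup\Sigma)^*$ derivable from $Af$. Choose $k_m\ge2$ which serves in Lemma 1 for all of these finitely many languages, and put $c=\max(2,|N\cup\Sigma|)$.

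Fix a derivation tree for $w$, and let $p$ be a vertex with label $Af\omega$, where $\omega$ is a string of indices. On each path from $p$ to a leaf take the first vertex which is a terminal or has index string $\omega$. Call these vertices the *exits* of $p$. List them from left to right, and let $u_1,\dots,u_r$ be the subwords of $w$ which they yield. This gives a frame
$$\Phi(p)=(x;u_1,\dots,u_r;y).$$
Let $\mathcal F$ consist of the frames $\Phi(p)$ together with all frames of $w$ of size at most $2$. The latter satisfy (2) and (3) trivially. The exits of the root are the leaves, so (1) holds.

Let $z_i\in N\cup\Sigma$ be the symbol at the $i$th exit of $p$. No index of $\omega$ is consumed between $p$ and its exits, so $z_1\cdots z_r\in Y(A,f)$. Conversely, suppose $z_{i_1}\cdots z_{i_s}\in Y(A,f)$ for some sequence $i_1,\dots,i_s$. Append $\omega$ to all index strings in a derivation of this word, and continue with the subtrees at the corresponding exits. This derives $u_{i_1}\cdots u_{i_s}$ from $Af\omega$, whence $xu_{i_1}\cdots u_{i_s}y\in L$. Now (2) follows from Lemma 1, and (3) follows on giving $u_i$ the color $z_i$.

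For (4), take a frame in $\mathcal F$ of size $r\ge3$ and write it as $\Phi(p)$ with $p$ as far from the root as possible. The production at $p$ is not of the form $A\to a$ or $Af\to B$, since these give a single exit.

If it has the form $A\to BC$, the exits of $p$ are those of its first child followed by those of its second. This is a suitable bracketing with $s=2$.

Otherwise $p$ has one child $q$, with label $Bf'f\omega$. Each exit of $q$ is a terminal or has index string $f\omega$. The exits of $p$ are obtained by replacing each nonterminal exit $q'$ of $q$ with the exits of $q'$. So $\Phi(p)$ has a bracketing whose outer frame is $\Phi(q)$ and whose inner frames are the $\Phi(q')$ and some frames of size $1$. If $s=r$ then $\Phi(q)=\Phi(p)$, and if $s=1$ then $\Phi(q')=\Phi(p)$ for the only exit $q'$ of $q$. Both contradict the choice of $p$. This proves Theorem A. □

## Section 4. Rigid Curves.

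The idea behind Theorem B is as follows. A word in the word problem of $\mathbb Z^2$ traces a closed curve. If the curve is a suitably perturbed circle, Theorem A gives a sequence of gradually coarsening partitions of it into arcs. In each partition the arcs have boundedly many displacement vectors, and each arc is cancelled by boundedly many others. In this section we construct a curve which is rigid in two ways: long stretches of it cannot be nearly tiled by arcs with few displacements, and a few arcs cannot grow in small steps while continuing to cancel. We use zigzags on many scales, as is done for one-dimensional problems in [CV] and [BEEGL].

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ with the arc length metric, and put $e(\theta)=(\cos\theta,\sin\theta)$. For an arc $I$ running counterclockwise from $\theta$ to $\theta'$, let $|I|$ be its length. For any map $g:\mathbb T\to\mathbb R^2$ put $g[I]=g(\theta')-g(\theta)$.

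Fix an integer $C\ge3$ and put $\kappa=5^{-4C}/4$. Call $g$ *$(\delta,\epsilon)$-rigid* if it satisfies both of the following conditions.

**(R1)** There do not exist $\theta_0,\dots,\theta_{2C+2}\in\mathbb T$ at mutual distances at least $\delta$ and $p_0,\dots,p_{2C+2}\in\mathbb R^2$ such that $|p_l-g(\theta_l)|\le\epsilon$ for all $l$ and the differences $p_l-p_{l-1}$ take at most $C$ values.

**(R2)** Let $I_1(t),\dots,I_q(t)$, with $q\le C$, be arcs with disjoint interiors, defined for integers $a\le t\le b$, with $I_l(t)\subseteq I_l(t+1)$. If their total length grows by at most $\epsilon$ at each step and by at least $\delta$ in all, then $\left|\sum_l g[I_l(t)]\right|>\epsilon$ for some $t$.

The triangle inequality shows that each condition is *stable*: if $g$ satisfies it for $(\delta,\epsilon)$ and $\sup|g'-g|\le\epsilon'\le\epsilon/(2C+1)$, then $g'$ satisfies it for $(\delta,\epsilon')$.

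**Lemma 2.** *Let $\rho:\mathbb T\to[1,2]$ be Lipschitz and $\delta,\eta\in(0,1)$. There is a $1$-Lipschitz $h:\mathbb T\to[0,\eta]$ such that $(\rho+h)e$ satisfies* (R1) *for $\delta$ and some $\epsilon>0$.*

*Proof.* Divide $\mathbb T$ into equal arcs of length $\sigma<\min(\eta,\delta/4)$. Give $h$ independent random values, uniform in $[0,\sigma]$, at the division points, and interpolate linearly. Each $h(\theta)$ has density at most $2/\sigma$, and the values of $h$ at points with mutual distances at least $\delta/2$ are independent. The function
$$D(p)=|p|-(\rho+h)(\arg p)$$
vanishes on the curve $(\rho+h)e$. It is Lipschitz on $\{|p|\ge1/2\}$ with a constant independent of $h$.

Put $d=2C+2$. Let $\Omega$ be the set of tuples $(p_0,\dots,p_d)$ with $1/2\le|p_l|\le4$ whose arguments have mutual distances at least $\delta/2$ and whose consecutive differences take at most $C$ values. Such a tuple is determined by $p_0$, by $C$ vectors, and by one of finitely many patterns. Thus $\Omega$ is a bounded subset of a finite union of linear spaces of dimension at most $d$, and it contains an $\epsilon$-net with $O(\epsilon^{-d})$ members. Here implied constants are independent of $\epsilon$ and $h$.

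If $\epsilon$ is small and (R1) fails, the offending tuple lies in $\Omega$ and has $D(p_l)=O(\epsilon)$ for all $l$. The same then holds for some member of the net. For a fixed member this has probability $O(\epsilon^{d+1})$. So (R1) holds outside an event of probability $O(\epsilon)$, which is less than $1$ for small $\epsilon$. □

**Lemma 3.** *Let $\rho:\mathbb T\to[1,2]$ be $M$-Lipschitz, let $\delta,\eta\in(0,1)$, and put $\alpha=(M+2)/\kappa$. There is an $\alpha$-Lipschitz $h:\mathbb T\to[0,\eta]$ such that $(\rho+h)e$ satisfies* (R2) *for $\delta$ and some $\epsilon>0$.*

*Proof.* Divide $\mathbb T$ into closed arcs of equal length $\sigma$, called *cells*, where $\delta/\sigma-1\ge8C/\kappa$. Put the cells in any order. Give each cell $Q$ a positive number $\lambda_Q\le\min(\kappa\sigma,\eta/\alpha)$ such that $\sigma/\lambda_Q$ is an even integer and $\lambda_{Q'}\le\lambda_Q/(16C)$ whenever $Q'$ comes after $Q$.

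Divide $Q$ into segments of length $\lambda_Q$ and call their ends *corners*. Let $h_Q$ vanish outside $Q$, take the values $0,\alpha\lambda_Q,0,\dots,\alpha\lambda_Q,0$ at successive corners, and be linear in between. Put $h=\sum_Qh_Q$ and $\epsilon=\min_Q\lambda_Q/16$. Then $h$ is $\alpha$-Lipschitz with values in $[0,\eta]$. Also $\rho e$ is $\alpha\kappa$-Lipschitz and each $h_Qe$ is $2\alpha$-Lipschitz.

Suppose that arcs $I_l(t)$ violate (R2). Put
$$F_0(t)=\sum_l(\rho e)[I_l(t)],\qquad F_Q(t)=\sum_l(h_Qe)[I_l(t)],\qquad F=F_0+\sum_QF_Q,$$
so that $|F(t)|\le\epsilon$ for all $t$. Each of the at most $2C$ endpoints moves monotonically along an arc, its *track*, and the tracks have disjoint interiors. By *travel* we mean the length swept out by the endpoints.

Call a cell *bad* if it contains an endpoint of some $I_l(a)$ or $I_l(b)$, and *good* otherwise. A good cell meets at most one track. There are at most $8C$ bad cells, so the travel in bad cells is at most $8C\sigma$ in all.

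We can cut from $[a,b]$ at least $\delta/\sigma-1$ consecutive time intervals, each with total travel between $\sigma/2$ and $\sigma$. In one of them the travel in bad cells is at most $\kappa\sigma$. From now on consider only that interval. During it at most $4C$ cells have positive travel.

Let $Q$ be a good cell with travel $d>0$, write $\lambda=\lambda_Q$, and let $D$ be the travel in the good cells which come before $Q$. The endpoint visiting $Q$ sweeps over at least $d/\lambda-1$ consecutive corners. For each of these corners, note the first time at which the endpoint is at or beyond it; the endpoint is then within $\epsilon$ of that corner. Between two successive such times:

- $F_Q$ changes by at least $\alpha\lambda-2\alpha\epsilon$;
- $F$ changes by at most $2\epsilon$;
- the sum of the $F_{Q'}$ over all cells after $Q$ changes by at most $\alpha\lambda/4$, since its norm never exceeds $2C\cdot\alpha\lambda/(16C)$.

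Hence the sum of $F_0$ and the $F_{Q'}$ over all cells before $Q$ changes by at least $\alpha\lambda/2$. The total variation of this sum is at most $\alpha\kappa\sigma+2\alpha(\kappa\sigma+D)$. Therefore
$$(d/\lambda-2)\,\alpha\lambda/2\le\alpha(3\kappa\sigma+2D),$$
and so $d\le8\kappa\sigma+4D$.

By induction, the first $p$ good cells with positive travel have total travel at most $2\kappa\sigma(5^p-1)$. The travel in all cells is thus at most $\kappa\sigma+2\kappa\sigma(5^{4C}-1)<\sigma/2$, a contradiction. □

In the next lemma it is essential that $M$ does not depend on $H$.

**Lemma 4.** *Given $C$ and $J$ there is an $M$ with the following property. For every $H\ge2$ there are an $M$-Lipschitz $\rho:\mathbb T\to[1,2]$ and positive numbers $\tau,\delta_0,\dots,\delta_J$ with*
$$\delta_0=1/H,\qquad \delta_{j+1}\le\delta_j^2/H,$$
*such that every $g$ with $\sup|g-\rho e|\le\tau$ is $(\delta_j,H\delta_{j+1})$-rigid for all $j<J$.*

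*Proof.* Put $M_0=0$, $M_{j+1}=M_j+(M_j+2)/\kappa+1$, and $M=M_J$. Start with $\rho_0=1$ and $\tau_0=1$. Suppose we have $\delta_0,\dots,\delta_j$, an $M_j$-Lipschitz $\rho_j:\mathbb T\to[1,2)$, and $\tau_j>0$ such that all maps within $\tau_j$ of $\rho_je$ have the required rigidity for indices less than $j$.

Apply Lemma 3 and then Lemma 2, both with $\delta=\delta_j$, to obtain an $M_{j+1}$-Lipschitz function $\rho_{j+1}$. Take the two values of $\eta$ so small that $\rho_{j+1}<2$, that $\rho_{j+1}-\rho_j\le\tau_j/2$, and that by stability (R2) survives the second perturbation. Then $\rho_{j+1}e$ is $(\delta_j,\epsilon)$-rigid for some $\epsilon>0$.

Choose $\delta_{j+1}\le\delta_j^2/H$ with $H\delta_{j+1}\le\epsilon/(2C+1)$, and put $\tau_{j+1}=\min(\tau_j/2,H\delta_{j+1})$. Stability completes the inductive step. Finally take $\rho=\rho_J$ and $\tau=\tau_J$. □

## Section 5. Proof of Theorem B.

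Let $\Sigma=\{-1,0,1\}^2$, and let $L$ be the set of words over $\Sigma$ whose letters add up to zero. Suppose that $L$ satisfies the conclusion of Theorem A. Put
$$C=1+\max(c,k_1),\qquad K=(C+1)^C,\qquad J=(8C+12)K.$$
Take $M$ from Lemma 4, and put
$$\Lambda=M+2,\qquad \psi=\frac1{4\Lambda},\qquad B=(5C\Lambda)^2,\qquad H=CB.$$
Take $\rho$, $\tau$ and the $\delta_j$ from Lemma 4. The curve $\gamma=\rho e$ is $\Lambda$-Lipschitz.

Choose $n$ so large that $\ell=2\pi\Lambda/n$ satisfies $2\ell\le\tau$ and $8\ell\le\delta_J$. Obtain $g$ from $\gamma$ by rounding both coordinates down to multiples of $\ell$. Then $g$ is $(\delta_j,H\delta_{j+1})$-rigid for all $j<J$, and $|g[I]-\gamma[I]|\le2\ell$ for every arc $I$.

Divide $\mathbb T$ into consecutive equal arcs $E_1,\dots,E_n$. The vectors $g[E_i]/\ell$ lie in $\Sigma$ and spell a word $w\in L$. From now on all arcs are unions of the $E_i$, and we identify occurrences of subwords of $w$ with arcs. Call $g[I]$ the *value* of $I$. It is $\ell$ times the sum of the letters of $I$. We need two estimates.

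**(E1)** *Every arc satisfies $|g[I]|\le2\Lambda|I|$. If $\delta_J\le|I|\le\pi$, then $|g[I]|\ge|I|/4$.*

The upper bound holds because each letter has norm at most $\sqrt2$. For the lower bound, $\rho\ge1$ gives $|\gamma[I]|\ge|e[I]|\ge|I|/2$, and $2\ell\le|I|/4$.

**(E2)** *Suppose at most $C$ arcs with disjoint interiors lie in an arc of length $\psi$, and their values add up to zero. Then together they contain at most $4C\Lambda$ letters.*

Let the containing arc begin at $\theta_0$. The component of $\gamma(\theta)$ in the direction $e(\theta_0+\pi/2)$ is $\rho(\theta)\sin(\theta-\theta_0)$. Almost everywhere on the containing arc, its derivative is at least $\cos\psi-M\psi\ge1/2$. The sum of the vectors $\gamma[I]$ over our arcs has norm at most $2C\ell$. So their total length is at most $4C\ell=4C\Lambda\cdot2\pi/n$, which proves (E2).

**Lemma 5.** *There are partitions $P_0,\dots,P_R$ of $\mathbb T$ into arcs with the following properties.*

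(a) *The arcs of $P_0$ have length at most $\delta_1$, and some arc of $P_R$ has length at least $\delta_0$.*

(b) *Each arc of $P_{t+1}$ is a union of at most $B$ arcs of $P_t$.*

(c) *The arcs of $P_t$ have at most $C$ different values.*

(d) *Each arc of $P_t$ belongs to a set of at most $C$ arcs of $P_t$ whose values add up to zero.*

*Proof.* Let $\mathcal F$ be the family of frames of $w$ given by Theorem A. A frame $(x;u_1,\dots,u_r;y)\in\mathcal F$ partitions $\mathbb T$ into the arcs $u_i$ and, if it is nonempty, the arc $yx$. By (3), factors of the same color have the same value, so this partition satisfies (c). By (2) with $m=1$ it satisfies (d).

Let $P_0$ come from the frame in (1). Suppose $P_t$ comes from a frame in $\mathcal F$ and all its arcs are shorter than $\delta_0$. That frame has size at least $3$. Bracket it as in (4), with products $v_1,\dots,v_s$.

Apply (2) with $m=1$ to the $j$th inner frame. Fewer than $C$ factors are kept, and the omitted ones form at most $C$ arcs whose values add up to zero. Hence $|g[v_j]|\le2\Lambda C\delta_0<\psi/4$. The complement of $v_j$ has the opposite value, so by (E1) either $v_j$ or its complement is shorter than $\psi$. If $v_j$ is shorter than $\psi$, then (E2) shows that it consists of at most $C+4C\Lambda\le5C\Lambda$ arcs of $P_t$.

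If every $v_j$ is shorter than $\psi$, let $P_{t+1}$ come from the outer frame. Then (b) holds.

Otherwise the complement of some $v_j$ is shorter than $\psi$. Let $P_{t+1}$ come from the $j$th inner frame. Its only arc which may be new is that complement. Apply (2) to the outer frame, keeping $v_j$. The omitted $v_i$ form at most $C$ arcs inside the complement, and their values add up to zero. By (E2), $s\le5C\Lambda$. The complement consists of $yx$ and $s-1$ arcs $v_i$ shorter than $\psi$, so it is a union of at most $s\cdot5C\Lambda\le B$ arcs of $P_t$.

The size of the frame decreases at each step. So the construction stops, and it can stop only when an arc of length at least $\delta_0$ has appeared. □

Let $W_t$ be the set of sums of at most $C$ values of arcs of $P_t$, including the empty sum. By (c), $|W_t|\le K$. We will contradict this bound by finding a time $t$ at which $W_t$ contains vectors of $K$ different orders of magnitude.

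Say that an interval of integers $[a,b]\subseteq[0,R]$ has *order $j$* if there is an arc $Y$ with $|Y|\ge\delta_j$ which is a union of arcs of $P_a$ of length at most $\delta_{j+1}$ and lies in a single arc of $P_b$.

**Lemma 6.** *Suppose $[a,b]$ has order $j$, where $j+8C+12\le J$. Then it has a subinterval $[a',b']$ of some order $j'$, with $j<j'\le j+8C+9$, such that for each $t\in[a',b']$ there is a $z\in W_t$ with $\delta_{j'+3}\le|z|<\delta_{j+3}$.*

*Proof.* Consider the $C+1$ ranges $[\delta_{i+7},\delta_i)$ with $i=j+4+8l$, $0\le l\le C$. Since $2\Lambda\delta_{i+8}<\delta_{i+7}/4$, (E1) shows that arcs with lengths in different ranges have different values. By (c) we can fix such an $i$ for which no arc of $P_a$ has length in $[\delta_{i+7},\delta_i)$. Call an arc *long* if its length is at least $\delta_i$, and *short* if its length is less than $\delta_{i+5}$.

*Case 1. For some $b'\in[a,b]$ there is an arc $X\in P_{b'}$ which is neither long nor short.*

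All arcs of $P_a$ in $X$ are shorter than $\delta_{i+7}$. Let $a'\in(a,b']$ be the first time $t$ at which $X$ contains an arc of $P_t$ of length at least $\delta_{i+7}$. By (b), the arcs of $P_{a'}$ in $X$ have length at most $B\delta_{i+7}\le\delta_{i+6}$. Thus $[a',b']$ has order $j'=i+5$.

For each $t\in[a',b']$, some arc of $P_t$ in $X$ has length in $[\delta_{i+7},\delta_i)$. By (E1) its value $z$ satisfies $\delta_{i+8}\le|z|<\delta_{i-1}\le\delta_{j+3}$, as required.

*Case 2. For all $t\in[a,b]$ every arc of $P_t$ is long or short.*

Let $Y$ be an arc showing that $[a,b]$ has order $j$. We claim that the short arcs of $P_a$ in $Y$ have total length at least $\delta_{i+1}$. If not, $Y$ contains at least $(\delta_j-\delta_{i+1})/\delta_{j+1}\ge2C+3$ long arcs of $P_a$. Let $X_1,\dots,X_{2C+2}$ be the first $2C+2$ of them. Let $\theta_0$ be the beginning of $X_1$ and $\theta_l$ the end of $X_l$. These points have mutual distances at least $\delta_i$. By (E1) the points
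$$p_l=g(\theta_0)+g[X_1]+\dots+g[X_l]$$
satisfy $|p_l-g(\theta_l)|\le2\Lambda\delta_{i+1}\le H\delta_{i+1}$. In view of (c) this contradicts (R1), and the claim follows. As $Y$ lies in a long arc of $P_b$, the total length of the long arcs grows by at least $\delta_{i+1}$ during $[a,b]$.

Next we find a long arc which grows while no long arcs merge. Put $\nu=2\pi/\delta_i$, and note that $\nu^2\le1/\delta_{i+1}$. For $a\le t<b$, the short arcs of $P_t$ inside any one arc of $P_{t+1}$ have total length at most $B\delta_{i+5}<\delta_i$. So each long arc of $P_{t+1}$ contains a long arc of $P_t$. The number of long arcs, which lies between $1$ and $\nu$, therefore never increases.

The steps at which this number drops account for growth at most $\nu^2B\delta_{i+5}\le\delta_{i+1}/2$. They cut $[a,b]$ into at most $\nu$ intervals, on each of which the long arcs can be listed as $I_1(t),I_2(t),\dots$ with $I_l(t)\subseteq I_l(t+1)$. On one of these intervals, some $I_l$ grows by at least
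$$\delta_{i+1}/(2\nu^2)\ge\delta_{i+1}^2/2\ge\delta_{i+2}.$$

Let $a_1$ be the beginning of that interval. Apply (d) to this arc at time $a_1$, and renumber so that the long arcs in the resulting set are $I_1(a_1),\dots,I_q(a_1)$, where $q\le C$. On that interval put
$$F(t)=\sum_{l\le q}g[I_l(t)]\in W_t,\qquad U(t)=\sum_{l\le q}|I_l(t)|.$$
By (E1),
$$|F(a_1)|\le2\Lambda C\delta_{i+5},\qquad |F(t)-F(t')|\le2\Lambda|U(t)-U(t')|.$$
At each step $U$ grows by at most $CB\delta_{i+5}\le\delta_{i+4}$. So we can choose $b_1$ with $\delta_{i+2}\le U(b_1)-U(a_1)\le2\delta_{i+2}$. Then $|F(t)|<\delta_{i+1}$ throughout $[a_1,b_1]$.

By (R2) for $(\delta_{i+2},H\delta_{i+3})$, there is a $t^*\in[a_1,b_1]$ with $|F(t^*)|>H\delta_{i+3}$. On at least one side of $t^*$ the function $U$ grows by $\delta_{i+3}$ or more. Hence $t^*$ is an end of an interval $[a',b']\subseteq[a_1,b_1]$ on which $U$ grows by an amount between $\delta_{i+3}$ and $2\delta_{i+3}$. For all $t\in[a',b']$ we have
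$$\delta_{i+3}\le(H-4\Lambda)\delta_{i+3}\le|F(t)|<\delta_{i+1}.$$

Finally, between times $a'$ and $b'$ one of the at most $2C$ endpoints of $I_1,\dots,I_q$ sweeps out an arc of length at least $\delta_{i+3}/(2C)\ge\delta_{i+4}$. This arc lies in a single arc of $P_{b'}$. Since no long arcs merge, it is a union of short arcs of $P_{a'}$. Thus $[a',b']$ has order $j'=i+4$, and $z=F(t)$ satisfies the required bounds. □

By (a) and (b) the interval $[0,R]$ has order $0$. The choice of $J$ allows us to apply Lemma 6 $K$ times in succession. We obtain nested nonempty intervals of orders $0=j_0<j_1<\dots<j_K$. If $t$ lies in the last of them, then for each $s=1,\dots,K$ the set $W_t$ contains a vector with norm in $[\delta_{j_s+3},\delta_{j_{s-1}+3})$. It also contains $0$. So $|W_t|>K$, and this contradiction proves Theorem B. □

## Section 6. Proof of Theorem C.

It suffices to show that a finitely generated amenable group $G$ with indexed word problem is virtually cyclic. Let $\Sigma$ consist of generators of $G$, their formal inverses, and as many further letters again, all representing $1$. Let $L$ be the word problem, and let $p_n$ be the probability that a uniformly random word of length $n$ lies in $L$. We use three standard facts.

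(i) Since $G$ is amenable, $\limsup p_n^{1/n}=1$ (Kesten [K]).

(ii) If $G$ is not virtually nilpotent, then $p_n=O(n^{-d})$ for every $d$ (Gromov and Varopoulos; see [VSC, Chapter VI]).

(iii) The canonical trace on the von Neumann algebra of $G$ satisfies Hölder's inequality $|\operatorname{tr}(x_1\cdots x_s)|\le\prod_i(\operatorname{tr}|x_i|^s)^{1/s}$ (see [FK, Theorem 4.2]).

Let $\mu$ be the average of the letters of $\Sigma$ in this algebra. By the choice of $\Sigma$ it is a positive operator, and $p_s=\operatorname{tr}\mu^s$. Fix $g_0,\dots,g_s\in G$ and let $a_1,\dots,a_s$ be independent random letters. By (iii),
$$\Pr(g_0a_1g_1\cdots a_sg_s=1)=\operatorname{tr}(g_0\mu g_1\cdots\mu g_s)\le p_s.\tag{$*$}$$

Take $k$ from Corollary 2 and let $n\ge k$. Every word of $L$ of length $n$ has a set $E$ of positions which spells a word of $L$, is a union of at most $k$ intervals, and satisfies $n/k\le|E|\le n-n/k$. There are at most $n^{2k}$ possible sets $E$.

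Fix one, with $|E|=l$. In a random word the letters in $E$ spell a word of $L$ with probability $p_l$. Whatever these letters are, $(*)$ shows that the whole word lies in $L$ with conditional probability at most $p_{n-l}$. Hence
$$p_n\le n^{2k}\max_l\,p_lp_{n-l},$$
where the maximum is over all $l$ with $l,n-l\ge n/k$. It follows that $q_n=(k^2n)^{2k}p_n$ satisfies $q_n\le\max_lq_lq_{n-l}$.

Suppose $G$ is not virtually nilpotent. By (ii) there is an $n_0\ge k$ such that $q_n\le1/2$ for all $n\ge n_0/k$. Then $q_n\le2^{-n/n_0}$ for $n_0/k\le n\le n_0$, and by induction also for all $n>n_0$. This contradicts (i).

So $G$ has a torsion-free nilpotent subgroup $G_0$ of finite index, and by Theorem B the group $G_0$ does not contain $\mathbb Z^2$. The quotient of a torsion-free nilpotent group by its center is torsion-free. If $G_0$ were nonabelian, a noncentral element and a nontrivial central element would therefore generate $\mathbb Z^2$. Thus $G_0$ is free abelian of rank at most one, and $G$ is virtually cyclic. □
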